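\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divisor}{div}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Knr}{K^{\mathrm{nr}}}
\newcommand{\an}{\mathrm{an}}

\title{Sarkisov's Theorem for Finite Covers of a Conic Bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Sarkisov's irrationality theorem for conic bundles from birational maps to dominant maps of any degree and any monodromy. Let $X\to S$ be a conic bundle in characteristic zero with normal crossing discriminant $\Delta\neq0$. If $4mK_S+\Delta$ is pseudoeffective, then every uniruled cover of $X$ of degree $m$ with connected fibers over $S$ is birational to $X$, and for $m\geq2$ no such cover is rational. This follows from a canonical bundle formula for fibrations in curves, in which fibers that are not split contribute in the same way as multiple fibers.
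\end{abstract}

\maketitle

\section{Introduction}

A conic bundle $X\to S$ is described by a $2$-torsion class in the Brauer group of the function field of $S$. The divisor $\Delta$ along which this class ramifies, the discriminant, controls much of the birational geometry of $X$. For instance, a disconnected discriminant lies behind the irrational unirational threefolds of Artin and Mumford \cite{AM}. Iskovskikh showed that a minimal conic bundle over the projective line with at least eight singular fibers has no second conic bundle structure \cite{Isk}. Sarkisov proved the same in every dimension for standard conic bundles with $|4K_S+\Delta|\neq\emptyset$ \cite{Sar80,Sar82}; see also \cite{Pro}. In particular, these varieties are not rational. Iskovskikh conjectured that a sufficiently general one of large discriminant is not even unirational (see \cite{DJR}).\\

The conjecture concerns finite covers of $X$, and so it raises the question of whether Sarkisov's theorem has an analogue for covers. Our aim is to prove such an analogue. Every cover of $X$ is the composite of a base change and a cover whose generic fiber over the new base is geometrically connected. We study covers of the second kind and ask which of them are uniruled or rational.\\

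The theorems of Iskovskikh and Sarkisov treat degree one, by the Noether--Fano method. Pukhlikov excluded abelian Galois parametrizations of certain Fano varieties and Mori fiber spaces; see \cite{Puk} and the references in \cite{DJR}. Diller, Ji, and Riedl proved that a conic bundle over $\PP^2$ with very general discriminant of degree at least $18$ has no rational multisection of degree two \cite{DJR}. We know of no published version of Sarkisov's theorem for covers with arbitrary monodromy. We bound from below the canonical class of a variety $P$ fibered in curves of positive genus over $S$ in the following cases:
\begin{enumerate}
\item[(A)] the generic fiber maps with degree $m$ to a conic, or to any Severi--Brauer variety, that ramifies along $\Delta$;
\item[(B)] the generic fiber has genus $g$ and the fibers along $\Delta$ are not split.
\end{enumerate}

Let $k$ be a field of characteristic zero, and let $f\colon P\dashrightarrow S$ be a dominant rational map of smooth projective varieties with $\dim P=\dim S+1\geq 2$. Assume that $k(S)$ is algebraically closed in $k(P)$. Then $k(P)$ is the function field of a smooth, projective, geometrically connected curve $\Gamma$ over $k(S)$. Denote its genus by $g$. Case (A) leads to our main result.

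\begin{thm}\label{thm:covers}
Let $X\to S$ be a conic bundle whose discriminant $\Delta$ is nonzero and has normal crossings. Suppose that $f$ factors through a dominant rational map $P\dashrightarrow X$ of degree $m$.
\begin{enumerate}
\item If $g\geq1$, then $K_P-f^*\left(K_S+\frac1{4m}\Delta\right)$ is pseudoeffective.
\item If $4mK_S+\Delta$ is pseudoeffective and $P$ is uniruled, then $P$ is birational to $X$ over $S$.
\item If $4mK_S+\Delta$ is pseudoeffective and $m\geq2$, then $P$ is not rational.
\item If $4mK_S+\Delta$ is big and $g\geq2$, then $P$ is of general type.
\end{enumerate}
\end{thm}

The theorem requires no generality of $X$, and for $m=1$ the divisor $4mK_S+\Delta$ is Sarkisov's.

Following Skorobogatov \cite{Sko}, say that $\Gamma$ is \emph{split} at a prime divisor $D\subset S$ if, on some smooth model of $P$, the fiber over the generic point of $D$ has a geometrically irreducible component of multiplicity one. For a conic, the divisors at which this fails are the components of the discriminant. Case (B) is the following statement, in which Sarkisov's divisor corresponds to the value $g=0$.

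\begin{thm}\label{thm:nonsplit}
Suppose that $g\geq1$. Let $\Delta$ be a reduced normal crossing divisor on $S$ such that $\Gamma$ is split at none of its components. Then
$$K_P-f^*\left(K_S+\tfrac1{4g+4}\Delta\right)$$
is pseudoeffective. In particular, $P$ is not uniruled if $(4g+4)K_S+\Delta$ is pseudoeffective.
\end{thm}

Both theorems come from the formula stated in Section \ref{sec:formula} and proved in Section \ref{sec:positive}. The idea is as follows. Zhang \cite{Zha} put a canonical metric on the dualizing sheaf of a curve, and Yuan \cite{Yua} proved that the resulting line bundle is nef in families. The difference between $K_P-f^*K_S$ and this bundle is a vertical divisor. Along a component of multiplicity one, its coefficient is the energy needed to spread a unit mass from that component to Zhang's measure on the reduction graph. If the fiber is not split, then the Galois group moves the component and fixes the measure. A function of small degree that separates the component from one of its conjugates then forces the energy to be large.\\

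The criterion of Enriques says that a conic bundle over a rational surface is unirational if and only if it has a rational multisection. As pointed out in \cite[Remark 2.3]{DJR}, it does not bound the degree of the multisection in terms of the degree of the parametrization. Our results give a substitute in which all degrees are controlled.

\begin{cor}\label{cor:threefold}
Let $X\to S_0$ be a conic bundle over a complex surface, and let $\PP^3\dashrightarrow X$ be dominant of degree $N$. Then there are a factorization $N=nm$, a smooth rational surface $S$ with a dominant map $S\dashrightarrow S_0$ of degree $n$, and a fibration $S\to\PP^1$ in rational curves whose general fiber meets the discriminant of the base change of $X$ in fewer than $12\max(m,2)$ points.
\end{cor}

We do not prove Iskovskikh's conjecture. For a given $X$, our results restrict only the covers of bounded degree, and they say nothing about base changes. Examples, including one showing that the local constant $\frac1{4m}$ is optimal, are in Section \ref{sec:examples}.\\

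\noindent\textbf{Notation.}
The symbols $k$, $f\colon P\dashrightarrow S$, $\Gamma$, and $g$ keep their meaning throughout, and $E=k(S)$. Varieties are geometrically integral. Rational means rational over $k$, and uniruled means geometrically uniruled. The discriminant of a conic bundle is the reduced ramification divisor of the Brauer class of its generic fiber. The map $f$ is defined outside a subset of codimension two, and $f^*$ denotes pull-back to its domain followed by closure. This operation preserves pseudoeffectivity. Recall that the canonical class of a smooth projective uniruled variety is not pseudoeffective.

\section{The Formula}\label{sec:formula}

Say that $f$ \emph{contracts no divisors} if every prime divisor $Z\subset P$ either dominates $S$ or dominates a prime divisor $D\subset S$. We call $Z$ horizontal in the first case and vertical in the second. For vertical $Z$, let $e_Z$ be its multiplicity in $f^*D$. The degree of a morphism from $\Gamma$ to a Severi--Brauer variety is the degree of the pull-back of $\OO(1)$ over an algebraic closure. For a conic, this is the usual degree.

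\begin{thm}\label{thm:formula}
Suppose that $g\geq1$ and that $f$ contracts no divisors. There are a pseudoeffective $\mathbb{R}$-divisor $M$ on $P$ and real numbers $I(Z)\geq0$, almost all zero, such that
\begin{equation}\label{eq:formula}
K_P\sim f^*K_S+M+\sum_{Z\ \mathrm{vertical}}\bigl(e_Z-1+e_ZI(Z)\bigr)Z.
\end{equation}
If $Z$ lies over $D$ and $e_Z=1$, then the following hold.
\begin{enumerate}
\item[(A)] If $\Gamma$ has a morphism of degree $m$ to a Severi--Brauer variety over $E$ whose class ramifies along $D$, then $I(Z)\geq\frac1{4m}$.
\item[(B)] If $k(D)$ is not algebraically closed in $k(Z)$, then $I(Z)\geq\frac1{4g+4}$.
\end{enumerate}
\end{thm}

The terms $e_Z-1$ are the familiar contribution of multiple fibers. For $g=1$, the divisor $M$ is $\mathbb{Q}$-linearly trivial, and \eqref{eq:formula} is a form of Kodaira's formula. The main point of the theorem is the pair of lower bounds for $I(Z)$.

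\section{Background}\label{sec:background}

Assume in this section that $g\geq1$ and that $f$ contracts no divisors. Fix a prime divisor $D\subset S$ with valuation $v=\ord_D$. Let $K$ be the completion of $E$ at $v$, let $\Knr$ be its maximal unramified extension, and let $\KK$ be the completion of an algebraic closure of $K$.

We first recall some facts about the Berkovich curve $\Gamma^{\an}$ over $\KK$; see \cite{BPR} for details. A point $y$ of type two is a valuation $v_y$ on $\KK(\Gamma)$ that extends $v$ and has transcendental residue field extension. The curve $\Gamma^{\an}$ retracts onto its minimal skeleton $\Sigma$, a finite metric graph that may be a point. Denote the retraction by $\tau$. Lengths are normalized so that the annulus $0<v(T)<1$ has length one. The group $\Gal(\overline K/K)$ acts by isometries and preserves $\Sigma$.

By a \emph{subgraph} we mean the union $G$ of $\Sigma$ with the paths from finitely many points of type two to $\Sigma$. The curve also retracts onto $G$. For $z\in\KK(\Gamma)^\times$, the function $u(x)=v_x(z)$ is piecewise affine on $G$. The slope formula \cite[Section 5]{BPR} says that for every $x\in G$,
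\begin{equation}\label{eq:slope}
\sum\bigl(\text{outgoing slopes of $u$ along $G$ at $x$}\bigr)=n_\infty(x)-n_0(x),
\end{equation}
where $n_\infty(x)$ and $n_0(x)$ count, with multiplicity, the poles and the zeros of $z$ that retract to $x$.

Let $Z\subset P$ be a prime divisor over $D$. The extensions of $e_Z^{-1}\ord_Z$ to $\KK(\Gamma)$ that restrict to $v$ on $\KK$ are points of type two and form one Galois orbit. We call them the points over $Z$. If $e_Z=1$, they correspond to the geometric components of the generic fiber of $Z\dashrightarrow D$, and each of them takes integer values on $\Knr(\Gamma)^\times$.\\

We next describe Zhang's metric \cite{Zha}. The admissible measure on $\Sigma$ is the probability measure
\begin{equation}\label{eq:measure}
\mu=\frac1g\left(\sum_x q(x)\,\delta_x+\sum_e\frac{dt}{\ell_e+R_e}\right).
\end{equation}
Here $q(x)$ is the genus of the residue curve at the vertex $x$, the edge $e$ has length $\ell_e$ and length element $dt$, and $R_e\in[0,\infty]$ is the resistance between the ends of $e$ after $e$ is removed. In particular, $\mu$ is Galois invariant.

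Let $y$ be a point of type two in a subgraph $G$. The Green function $g_\mu(y,\cdot)$ on $G$ has Laplacian $\delta_y-\mu$ and mean zero with respect to $\mu$. Put
$$I(y)=g_\mu(y,y)=\int_G\bigl(g_\mu(y,\cdot)'\bigr)^2\,dt\geq0.$$
This number does not depend on $G$, is constant on Galois orbits, and satisfies
\begin{equation}\label{eq:distance}
I(y)=I(\tau y)+\dist(y,\tau y).
\end{equation}
We define $I(Z)=I(y)$ for any point $y$ over $Z$. If $h$ is continuous and piecewise affine on $G$, then integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
\left(h(y)-\int h\,d\mu\right)^2\leq I(y)\int_G(h')^2\,dt.
\end{equation}

Let $\mathcal C$ be a semistable model of $\Gamma_\KK$ with skeleton $\Sigma$, and let $s$ be a nonzero rational $1$-form on $\Gamma_\KK$. Write $s=\varphi s_0$, where $s_0$ generates the relative dualizing sheaf $\omega_{\mathcal C}$ at the reduction of $y$. The order of $s$ at $y$ in the admissible metric is
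$$\ord^a_y(s)=v_y(\varphi)-I(\tau y).$$
It does not depend on the choice of $\mathcal C$.\\

We will use the following theorem of Yuan \cite[Section 2]{Yua}. For a smooth projective family of curves of genus at least two over a normal quasi-projective variety, the relative dualizing sheaf extends to a nef adelic line bundle on the total space, and this extension induces the admissible metric on every analytic fiber. The next proposition restates it in terms of divisors on $P$.

\begin{prop}\label{prop:M}
Let $s$ be a nonzero rational $1$-form on $\Gamma$. For horizontal $Z$, let $m_Z$ be the order of $s$ at the corresponding closed point of $\Gamma$. For vertical $Z$, let $m_Z=e_Z\ord_y^a(s)$, where $y$ is a point over $Z$. Then $M=\sum m_ZZ$ is a pseudoeffective $\mathbb R$-divisor on $P$.
\end{prop}

\begin{proof}
For all but finitely many vertical $Z$, the curve $\Gamma$ has good reduction with special fiber $Z$, and $s$ reduces to a nonzero form. Then $I(Z)=m_Z=0$, so the sum is finite. Changing $s$ changes $M$ by a principal divisor.

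Suppose that $g\geq2$. Spread $\Gamma$ out to a smooth projective family $U$ over an open subset of $S$, and apply Yuan's theorem. An adelic line bundle on $U$ with a rational section has an order along every prime divisor of $P$. These orders define a class in $N^1(P)_{\mathbb R}$ that depends linearly on the bundle. For Yuan's bundle, this is the class of $M$. For a nef line bundle on a projective model of $U$, it is the push-forward of a nef class, and hence is pseudoeffective. A strongly nef adelic line bundle is by definition a limit of such bundles in the boundary topology \cite{YZ}. The corresponding divisors on $P$ have a common finite support and converge coefficient by coefficient, so the limit class is pseudoeffective. Finally, $L$ is nef if there is a strongly nef $L'$ such that $aL+L'$ is strongly nef for all $a\geq1$. Dividing by $a$ and passing to the limit proves the claim.

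Suppose that $g=1$, and take $s$ regular. Let $\delta(s)\in E^\times$ be the discriminant of the Jacobian of $\Gamma$ with respect to $s$. The skeleton is a circle of length $\ell$, or a point if $\ell=0$, and $I=\ell/12$ on it. If $s=\varphi s_0$ with $s_0$ a global generator of $\omega_{\mathcal C}$, then $\delta(s)=\varphi^{-12}\delta(s_0)$ and $v(\delta(s_0))=\ell$. Hence $12\ord^a_y(s)=-v(\delta(s))$, and $12M=-\divisor\delta(s)$ is principal.
\end{proof}

\section{$\Gamma$ has positive genus}\label{sec:positive}

Assume throughout this section that $g\geq1$. Until the proof of Theorem \ref{thm:formula} is complete, assume also that $f$ contracts no divisors. Fix a prime divisor $Z$ over $D$ and a point $y$ over $Z$.

\subsection{$Z$ is arbitrary}

We begin by computing the admissible order of a differential. The lemma is a variant of the known behavior of the weight function away from the skeleton \cite{BN}.

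\begin{lem}\label{lem:dt}
Let $t\in\KK(\Gamma)$ be a unit at $y$ with nonconstant residue. Then $\ord^a_y(dt)=-I(y)$.
\end{lem}

\begin{proof}
Since the residue characteristic is zero, $dt$ generates the relative differentials at $y$ on any model in which $y$ is the generic point of a smooth part of the special fiber. Thus $\ord_y^a(dt)$ does not depend on the choice of $t$. Choose $\mathcal C$ so that $\tau y$ is a vertex. If $y=\tau y$, then $dt$ generates $\omega_{\mathcal C}$ at $y$, and we are done.

Otherwise, $y$ lies in the residue disc of a smooth point of the special fiber. Let $T$ be a local coordinate there, so that $dT$ generates $\omega_{\mathcal C}$. The point $y$ is the supremum norm of a disc $v(T-c)\geq v(\gamma)$, where $v(\gamma)=\dist(y,\tau y)$. We may take $t=(T-c)/\gamma$. Then
$$\ord_y^a(dt)=-v(\gamma)-I(\tau y)=-I(y)$$
by \eqref{eq:distance}.
\end{proof}

\begin{prop}\label{prop:identity}
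Formula \eqref{eq:formula} holds with $M$ as in Proposition \ref{prop:M}.
\end{prop}

\begin{proof}
Let $\theta$ be a nonzero rational form of top degree on $S$. Take $K_S=\divisor(\theta)$ and $K_P=\divisor(f^*\theta\wedge s)$. The divisor $K_P-f^*K_S-M$ does not depend on $\theta$ or $s$, so we may choose them separately for each prime divisor of $P$. Its coefficient along a horizontal divisor is zero, because $\Gamma$ is smooth over $E$.

For the vertical divisor $Z$, let $\pi$ be a uniformizer at $D$. Choose units $x_2,\dots,x_n$ at $D$ whose residues form a transcendence basis of $k(D)$, and a unit $t$ at $Z$ whose residue is transcendental over $k(D)$. Put $\theta=d\pi\wedge dx_2\wedge\dots\wedge dx_n$ and $s=dt$. Write $\pi=w\varpi^{e}$, where $e=e_Z$, the function $\varpi$ is a uniformizer at $Z$, and $w$ is a unit. Then
$$f^*\theta\wedge s=\varpi^{e-1}(ew\,d\varpi+\varpi\,dw)\wedge dx_2\wedge\dots\wedge dx_n\wedge dt$$
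has order $e-1$ along $Z$, while $\theta$ has order zero along $D$. Lemma \ref{lem:dt} gives $m_Z=-eI(Z)$. The coefficient along $Z$ is therefore $e-1+eI(Z)$.
\end{proof}

Both lower bounds will be deduced from the next lemma.

\begin{lem}\label{lem:energy}
Let $y'$ be a Galois conjugate of $y$, and let $z\in\KK(\Gamma)$ be a nonconstant function of degree at most $r$. Then
$$I(y)\geq\frac{|v_y(z)-v_{y'}(z)|}{4r}.$$
\end{lem}

\begin{proof}
Let $G$ be a subgraph that contains $y$ and $y'$, and put $u(x)=v_x(z)$. Since $I(y)=I(y')$, we may assume that $a=u(y)$ is smaller than $b=u(y')$. Define
$$h=\max\bigl(a,\min(b,u)\bigr).$$
Subdivide $G$ so that $u$ is affine on every edge, and let $c$ be a real number that is not the value of $u$ at a vertex. Add up \eqref{eq:slope} over the vertices at which $u<c$. The two contributions of an edge that joins two such vertices cancel. What remains is
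$$\sum_{u(x)=c}|u'(x)|=\sum_{u(x)<c}\bigl(n_\infty(x)-n_0(x)\bigr)\leq r.$$
It follows that
$$\int_G(h')^2\,dt=\int_a^b\sum_{u(x)=c}|u'(x)|\,dc\leq r(b-a).$$
Now apply \eqref{eq:CS} at $y$ and at $y'$. We obtain
$$b-a\leq\left|h(y')-\int h\,d\mu\right|+\left|h(y)-\int h\,d\mu\right|\leq2\sqrt{I(y)\,r\,(b-a)},$$
which is the asserted inequality.
\end{proof}

\subsection{$e_Z=1$ and $D$ is a ramification divisor}

Suppose that $e_Z=1$. Let $\psi\colon\Gamma\to V$ be a morphism of degree $m$ to a Severi--Brauer variety whose class $\alpha\in\Br(E)$ ramifies along $D$.

\begin{prop}\label{prop:A}
Under these assumptions, $I(Z)\geq\frac1{4m}$.
\end{prop}

\begin{proof}
The linear span of $\psi(\Gamma)$ is a twisted linear subvariety of $V$, so it has the same Brauer class. We may therefore assume that $\psi(\Gamma)$ spans $V$. Since $\Br(\Knr)=0$, the variety $V$ becomes a projective space over $\Knr$. Let $W$ be its space of linear forms. The descent datum of $V$ gives a semilinear action of $\Gal(\Knr/K)$ on $\End(W)$. The invariants form a central simple $K$-algebra $A$ of class $\pm\alpha$.

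Fix a nonzero $\lambda_0\in W$. The function $\lambda\mapsto v_y(\lambda/\lambda_0)$ is a norm on $W$, written additively, and it extends to a norm on $W\otimes\KK$. Hence
$$\Lambda_y=\{\lambda\in W: v_y(\lambda/\lambda_0)\geq0\}$$
is a lattice. Because $v_y$ takes integer values on $\Knr(\Gamma)^\times$, another choice of $\lambda_0$ multiplies $\Lambda_y$ by a scalar. So the order $\End(\Lambda_y)\subset\End(W)$ depends only on $y$, and a Galois automorphism $\sigma$ carries it to $\End(\Lambda_{\sigma y})$.

If this order were Galois stable, it would descend to an Azumaya algebra over the valuation ring of $K$ with generic fiber $A$. This is impossible, since $\alpha$ ramifies along $D$. Thus $\Lambda_{y'}\neq\Lambda_y$ for some conjugate $y'$, and there is a function $z=\lambda/\lambda_0$ with $v_y(z)\neq v_{y'}(z)$. Both values are integers, and $z$ has degree at most $m$. Lemma \ref{lem:energy} completes the proof.
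\end{proof}

\subsection{$e_Z=1$ and $Z$ is geometrically reducible over $D$}

Suppose now that $e_Z=1$ and that $k(D)$ is not algebraically closed in $k(Z)$.

\begin{prop}\label{prop:B}
Under these assumptions, $I(Z)\geq\frac1{4g+4}$.
\end{prop}

\begin{proof}
There is a point $y'\neq y$ over $Z$. Let $G$ be a subgraph that contains both. The map $f$ is smooth at the generic point of $Z$. By Hensel's lemma, almost all closed points of the residue curves at $y$ and $y'$ lift to $\Gamma(\Knr)$. Only finitely many of them correspond to directions along $G$. So there are points $p,p'\in\Gamma(\Knr)$ that retract on $G$ to $y$ and $y'$, respectively.

By the Riemann--Roch theorem, there is a nonconstant $z\in\Knr(\Gamma)$ of degree at most $g+1$ whose only pole is $p$. After subtracting a constant, we have $z(p')=0$. Put $u(x)=v_x(z)$. By \eqref{eq:slope}, the sum of the outgoing slopes of $u$ is negative at $y'$ and nonpositive at every point other than $y$. In particular, $u$ does not attain its minimum on $G$ at $y'$.

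If $u$ did not attain its minimum at $y$, then all slopes would vanish at every point where it does. The set of these points would be open and closed, and therefore equal to $G$, which is false. Hence $u(y)<u(y')$. Both values are integers, so Lemma \ref{lem:energy} applies with $r=g+1$.
\end{proof}

Propositions \ref{prop:M}, \ref{prop:identity}, \ref{prop:A}, and \ref{prop:B} together prove Theorem \ref{thm:formula}. We now drop the assumption that $f$ contracts no divisors.

\begin{prop}\label{prop:psef}
Let $\Delta$ be a reduced normal crossing divisor on $S$. Suppose that one of the following holds.
\begin{enumerate}
\item[(A)] $\varepsilon=\frac1{4m}$, and $\Gamma$ has a morphism of degree $m$ to a Severi--Brauer variety whose class ramifies along every component of $\Delta$.
\item[(B)] $\varepsilon=\frac1{4g+4}$, and $\Gamma$ is split at no component of $\Delta$.
\end{enumerate}
Then $K_P-f^*(K_S+\varepsilon\Delta)$ is pseudoeffective. If moreover $K_S+\varepsilon\Delta$ is big and $g\geq2$, then $P$ is of general type.
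\end{prop}

\begin{proof}
Only finitely many prime divisors of $P$ are mapped into subsets of codimension two, and each of them induces a divisorial valuation on $E$. Choose a birational morphism $\nu\colon S'\to S$ from a smooth projective variety on which these valuations appear as divisors. Then $f'\colon P\dashrightarrow S'$ contracts no divisors. Let $\Delta'$ be the strict transform of $\Delta$. Since $\Delta$ has normal crossings and $\varepsilon\leq\frac12$, the pair $(S,\varepsilon\Delta)$ is canonical. Therefore
$$K_{S'}+\varepsilon\Delta'\geq\nu^*(K_S+\varepsilon\Delta).$$

Apply Theorem \ref{thm:formula} to $f'$, and let $Z$ lie over a component of $\Delta'$. If $e_Z\geq2$, then its coefficient in \eqref{eq:formula} is at least $e_Z-1\geq\varepsilon e_Z$. If $e_Z=1$, then the coefficient is $I(Z)\geq\varepsilon$. All other coefficients are nonnegative. So the sum in \eqref{eq:formula} is at least $\varepsilon f'^*\Delta'$, and the first assertion follows.

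Put $L=K_S+\varepsilon\Delta$. If $g\geq2$, then $K_P$ is big on the generic fiber. If $L$ is big as well, then $K_P+cf^*L$ is big for large $c$. Adding the pseudoeffective class $c(K_P-f^*L)$ shows that $K_P$ is big.
\end{proof}

This proves Theorem \ref{thm:nonsplit} and parts (1) and (4) of Theorem \ref{thm:covers}. It also shows that $P$ is not uniruled when $g\geq1$ and $4mK_S+\Delta$ is pseudoeffective. Hence parts (2) and (3) remain to be proved only for $g=0$.

\section{$\Gamma$ has genus zero}

Let $X\to S$ and $\Delta\neq0$ be as in Theorem \ref{thm:covers}, and assume that $g=0$. Denote the generic fiber of $X\to S$ by $Q$.

\begin{prop}\label{prop:zero}
The variety $P$ is birational to $X$ over $S$. If it is rational, then $8K_S+\Delta$ is not pseudoeffective.
\end{prop}

\begin{proof}
The class of $Q$ is nonzero and is split by the function field of the conic $\Gamma$. The kernel of $\Br(E)\to\Br(E(\Gamma))$ is generated by the class of $\Gamma$, and a conic is determined by its class \cite[Chapters 1 and 5]{GS}. So $\Gamma\cong Q$.

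Now suppose that $k(P)=k(x_1,\dots,x_{n+1})$ is purely transcendental. We may assume that $x_1$ is nonconstant on $\Gamma$. For large $j$, the function $x_2+x_1^j$ has degree at least three on $\Gamma$. For all but finitely many $c\in k$, the zeros of $\varphi=x_2+x_1^j+c$ on $\Gamma$ are simple. Then $k(P)(\sqrt\varphi)$ is the function field of a geometrically connected curve of positive genus over $E$, and this curve has degree two over $\Gamma\cong Q$. On the other hand,
$$k(P)(\sqrt\varphi)=k(x_1,\sqrt\varphi,x_3,\dots,x_{n+1})$$
is purely transcendental. Proposition \ref{prop:psef}, applied to a smooth projective model of this field, shows that $K_S+\frac18\Delta$ is not pseudoeffective.
\end{proof}

If $m\geq2$ and $K_S+\frac1{4m}\Delta$ is pseudoeffective, then so is $K_S+\frac18\Delta$. The proof of Theorem \ref{thm:covers} is complete. With all genera treated, we can deduce the corollary.

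\begin{proof}[Proof of Corollary \ref{cor:threefold}]
Let $E$ be the algebraic closure of $\CC(S_0)$ in $\CC(\PP^3)$. Put $n=[E:\CC(S_0)]$, $m=N/n$, and $\varepsilon=1/(4\max(m,2))$. Choose a smooth projective model $S$ of $E$ on which the discriminant $\Delta$ of the base change of $X$ has normal crossings. The surface $S$ is unirational, hence rational. The divisor $K_S+\varepsilon\Delta$ is not pseudoeffective. This is clear if $\Delta=0$, and otherwise it follows from Propositions \ref{prop:psef} and \ref{prop:zero}.

Run the minimal model program for the klt pair $(S,\varepsilon\Delta)$. We claim that every birational step contracts a $(-1)$-curve, so that $S$ stays smooth and $\Delta$ stays the discriminant. Let $C$ be an irreducible curve with $C^2<0$ and $(K_S+\varepsilon\Delta)\cdot C<0$, and suppose that $K_S\cdot C\geq0$. Then $\Delta\cdot C<0$, so $C$ is a component of $\Delta$, and
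$$2p_a(C)-2+(\Delta-C)\cdot C=(K_S+\Delta)\cdot C<0.$$
Thus $C\cong\PP^1$ meets the rest of $\Delta$ in at most one point. The residue of the Brauer class along $C$ is a nontrivial double cover of $C$ that ramifies only at singular points of $\Delta$ \cite[Section 3]{AM}. The affine line has no nontrivial \'etale double cover, so the claim follows.

The program ends with a Mori fiber space. If this is a $\PP^1$-bundle with fiber $F$, then $\Delta\cdot F<2/\varepsilon$. Otherwise it is $\PP^2$ with $\deg\Delta<3/\varepsilon$, and we take the pencil of lines through a general point.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{$S$ is a projective space}

Let $X\to\PP^n$ be a conic bundle with normal crossing discriminant of degree $d$. Let $P\dashrightarrow X$ be a cover of degree $m\leq d/(4n+4)$, and assume that $k(P)/k(X)$ has no proper intermediate field. This holds, for example, if $m$ is prime or if the monodromy is the full symmetric group. The algebraic closure of $k(\PP^n)$ in $k(P)$ then has degree $1$ or $m$. By Theorem \ref{thm:covers}, the variety $P$ is uniruled only if it is birational to a base change of $X$, or to $X$ itself over $\PP^n$. For threefolds the condition reads $d\geq12m$, and it applies to every smooth discriminant of that degree.

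\subsection{$S$ is a line over a nonclosed field}

Let $P\to\PP^1_k$ be a fibration of genus $g\geq1$ on a geometrically ruled surface. By Theorem \ref{thm:nonsplit}, the closed points with nonsplit fiber have total degree less than $8g+8$. Similarly, a conic bundle surface with discriminant of degree at least $8m$ has no geometrically ruled cover of degree $m$ with connected fibers of positive genus. For $m=1$, this is the threshold in Iskovskikh's theorem.

\subsection{The fiber has two conjugate components}

Suppose that $P\to X$ is a finite cover of degree $m$ that is \'etale over the node of the fiber of $X$ at the generic point of $D\subset\Delta$. Suppose also that the two lines of this fiber have smooth connected preimages. These are conjugate curves of some genus $q$ that meet in $m$ points, so $g=2q+m-1$. Assume that $g\geq1$. The skeleton consists of two vertices joined by $m$ edges of length one. By \eqref{eq:measure}, the measure $\mu$ has mass $q/g$ at each vertex and constant density $(m-1)/(gm)$ on each edge. For either vertex $y$, we find
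$$I(y)=m\int_0^1\frac1{m^2}\left(\frac12+\frac{m-1}{g}\Bigl(\frac12-t\Bigr)\right)^2dt=\frac1{4m}+\frac{(m-1)^2}{12mg^2}.$$
For $m\geq2$ we may let $q$ grow, so the constant in Theorem \ref{thm:formula}(A) cannot be improved. For $q=0$ we get $I(y)=1/(3g+3)$, so the constant in Theorem \ref{thm:formula}(B) is optimal up to a factor of at most $4/3$. When $g=1$, this is the coefficient $1/6$ of a fiber of type $\mathrm I_2$ in Kodaira's formula.

\end{document}
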